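\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\D}{{\rm D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Leb}{{\rm L}}

\begin{document}
\title[Sharp bounds for Bergman projections]{Sharp bounds for Bergman projections over homogeneous cones, with applications to symmetric domains of tube type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $1<p<\infty$ for which the Bergman projection of the tube domain over an arbitrary homogeneous convex cone is bounded on $\Leb^p$. The condition is $\max(p,p')<3+4/d$, where $d$ is an integer that can be read off the triangular group of the cone. We also obtain the exact range for power weights and mixed norms. For symmetric cones this proves the conjecture of B\'ekoll\'e, Bonami, Garrig\'os and Ricci in every rank; the rank two case was known.

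The proof treats the dual cone as the open dual orbit of a dilation group, a setting similar to that of F\"uhr and Raisi Tousi for generalized shearlet groups. The group is split into factors that consist of a one-parameter diagonal group and an abelian shearing group. On each factor, the decoupling theorem of Bourgain and Demeter reduces all losses to an arbitrarily small power of an envelope function.

As an application, the exact $\Leb^p$ range is found for all irreducible bounded symmetric domains of tube type.
\end{abstract}

\maketitle

\noindent {\small {\bf Keywords:} Bergman projection; homogeneous cone; tube domain; open dual orbit; shearing subgroup; decoupling}

\noindent{\small {\bf AMS Subject Classification:} 32A25; 32M10; 32M15; 42B15; 42C40}

\section{Introduction: Bergman projections on tube domains}

The Bergman projection of the upper half plane is bounded on $\Leb^p$ for all $1<p<\infty$. When the half line is replaced by a cone $\Omega$ with curved boundary in a vector space $V$, and the half plane by the tube $V+i\Omega$, the range of exponents shrinks. The problem of finding it goes back to B\'ekoll\'e and Bonami \cite{BB}, and a precise conjecture for symmetric cones came out of \cite{BBGR}. In this paper we solve the problem for all homogeneous cones.

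\subsection{Notation and preliminaries}

Throughout, $V$ is a real vector space of dimension $n$, with dual $V^*$, and $h^T$ is the transpose of a linear map $h$. The conjugate exponent of $p$ is $p'$. We write $X\preceq Y$ if $X\le CY$ for a constant $C$ that does not depend on the functions, group elements and summation ranges involved.

The Fourier transform is $\widehat f(\xi)=\int_V f(x)e^{-i\langle x,\xi\rangle}dx$. The support of $\widehat f$ is the {\bf spectrum} of $f$, and $\theta(\D)$ is the Fourier multiplier with symbol $\theta$. We also use these notions for functions on $V\times\R^N$, where they refer to the first variable only. With $\Lambda_hf=f\circ h$ for $h\in{\rm GL}(V)$, we have
\begin{equation}\label{eqn:conj}
 \theta(h^T\D)=\Lambda_h^{-1}\theta(\D)\Lambda_h~.
\end{equation}
Since $\Lambda_h$ is a multiple of an isometry of $\Leb^p$, linear changes of the frequency variable do not affect multiplier norms. For symbols supported in a fixed compact set, the norm of $\theta(\D)$ on $\Leb^p$, $1\le p\le\infty$, is $\preceq\|\theta\|_{C^{n+1}}$.

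\subsection{Homogeneous cones and their dilation groups}

An open convex cone $\Omega\subset V$ that contains no line is {\bf homogeneous} if its linear automorphisms act transitively on it. The structure theory is due to Vinberg \cite{Vi}. We use it in the matrix form given by Ishi \cite{Is}; see also \cite[Section 3]{GI}.

Let $N_1,\ldots,N_r$ be positive integers, and let $V_{lk}\subset\R^{N_l\times N_k}$, $1\le k<l\le r$, be subspaces such that
\begin{equation}\label{eqn:axioms}
 V_{lk}V_{kj}\subset V_{lj}~,\quad V_{lj}V_{kj}^T\subset V_{lk}\quad(j<k<l)~,\qquad XX^T\in\R I\quad(X\in V_{lk})~.
\end{equation}
Let $V$ be the space of symmetric block matrices whose diagonal blocks are scalar and whose block $(l,k)$ lies in $V_{lk}$ for $l>k$. Let $\Omega$ be the set of positive definite elements of $V$, and $\e\in\Omega$ the identity matrix. The lower triangular block matrices $T$ with diagonal blocks $t_kI$, $t_k>0$, and $T_{lk}\in V_{lk}$ form a group. The maps $y\mapsto TyT^T$ make up the {\bf dilation group} $H<{\rm GL}(V)$.

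By the cited results, every homogeneous cone is linearly isomorphic to such an $\Omega$, and $H$ acts simply transitively on $\Omega$. Moreover, the dual action $\xi\mapsto h^T\xi$ is simply transitive on the dual cone
\[
 \cO=\{\xi\in V^*:\langle y,\xi\rangle>0\mbox{ for all }y\in\overline\Omega\setminus\{0\}\}~.
\]
Thus $\cO$ is an {\bf open dual orbit} of $H$. We put
\[
 d_k=\sum_{l>k}\dim V_{lk}~,\qquad d(\Omega)=\max_k d_k~,\qquad \Delta(TT^T)=\prod_{k=1}^r t_k^2~.
\]
If $\Omega$ is an irreducible symmetric cone, then $r$ is its rank, all $V_{lk}$ have the same dimension, and $\Delta$ is the determinant of the associated Jordan algebra \cite[Chapter VI]{FK}. In this case $d(\Omega)=d_1=2n/r-2$.

\subsection{A sketch of earlier work}

For an irreducible symmetric cone of rank $r\ge2$ and $\nu>n/r-1$, consider the measure $\Delta(y)^{\nu-n/r}dx\,dy$ on $V+i\Omega$. The weighted Bergman projection is the orthogonal projection of the corresponding $\Leb^2$-space onto its subspace of holomorphic functions. Let
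\begin{equation}\label{eqn:pnu}
 p_\nu=2+\frac{\nu+\min(1,\nu)}{n/r-1}~.
\end{equation}
The conjecture of B\'ekoll\'e, Bonami, Garrig\'os and Ricci says that this projection is $\Leb^p$-bounded precisely for $p_\nu'<p<p_\nu$; see \cite{BBGR,BBGRS}. The next theorem collects what was known. It will not be used in the proofs.

\begin{theorem}\label{thm:cited}
In the above setting, let $p\ge2$.
\begin{enumerate}
\item[(a)] The projection is $\Leb^p$-bounded if $p<2+\nu/(n/r-1)$.
\item[(b)] It is unbounded if $p>p_\nu$.
\item[(c)] If $r=2$, it is bounded for $p<p_\nu$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) can be found in \cite{BBGR}, which extends the work \cite{BBPR} on light cones. That paper also ties the conjecture to Littlewood--Paley inequalities for the cone. For light cones, these are the plate inequalities studied, e.g., in \cite{GS} and proved in the sharp range by Bourgain and Demeter \cite{BD}. Part (c) is a consequence; see Bonami and Nana \cite{BN}.

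The analog of (a) for homogeneous cones is due to Nana and Trojan \cite{NT}, and a systematic theory for homogeneous Siegel domains was developed by Calzi and Peloso \cite{CP1,CP2}. In the unweighted case, these results give boundedness for $\max(p,p')<3+2/d(\Omega)$. To our knowledge, the conjecture has remained open for every irreducible symmetric cone of rank at least three.

\subsection{Aims of this paper}

We prove the following.
\begin{enumerate}
\item For every homogeneous cone and $1<p<\infty$, the Bergman projection of $V+i\Omega$ is $\Leb^p$-bounded iff
\[
 \max(p,p')<3+\frac{4}{d(\Omega)}~.
\]
Theorem \ref{thm:main} gives the exact range for all weights $\Delta^\lambda$, $\lambda>-1$, and all mixed norms with $1<p,q<\infty$.
\item The conjecture for symmetric cones holds in every rank (Corollary \ref{cor:symm}).
\item The unweighted range is also exact for the corresponding bounded symmetric domains (Corollary \ref{cor:bounded}).
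\end{enumerate}

Our method has parallels with the work of F\"uhr and Raisi Tousi \cite{FR} on vanishing moment criteria for wavelets. They transport estimates from an open dual orbit to the dilation group, and bound all relevant quantities by powers of one envelope function, which is small near the boundary of the orbit and at infinity. A weighted convolution inequality then finishes the argument. They make this explicit for products of a one-parameter diagonal group and an abelian shearing group derived from a nilpotent commutative algebra. Bergman projections are not considered in \cite{FR}, although symmetric cones are mentioned there as a possible further setting, with reference to \cite{Ch}.

The group $H$ is an iterated semidirect product of $r$ factors of a very similar kind, and we treat one factor at a time. There is an essential difference. In \cite{FR}, any power of the envelope can be paid for by additional vanishing moments. The Bergman kernel is given, so here the exponent has to be optimal. The orbits of our shearing groups are elliptic paraboloids, and this allows us to replace the triangle inequality by decoupling. The passage from paraboloids to the conical surfaces that we need uses the iteration of Pramanik and Seeger \cite{PS}, as in \cite[Section 8]{BD}.

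\section{Transferring the problem to the dilation group}

\subsection{Weights and mixed norms}

For $\alpha\in(0,\infty)^r$, let $\mu_\alpha$ be the image of the measure $\prod_kt_k^{\alpha_k-1}dT$ under $T\mapsto TT^T$. Computing column by column, one finds that the Jacobian of this map is a constant multiple of $\prod_kt_k^{d_k+1}$. Hence, up to a constant factor,
\begin{equation}\label{eqn:lambda}
 d\mu_\alpha=\Delta(y)^\lambda dy\qquad\mbox{if }\alpha_k=d_k+2\lambda+2\mbox{ for all }k~.
\end{equation}
Left multiplication by a fixed triangular matrix multiplies $\prod_kt_k^{\alpha_k-1}dT$ by a constant. Therefore $d\mu_\alpha(h\e)=\chi(h)\,dh$ for a left Haar measure $dh$ and a positive character $\chi$ of $H$.

We view a function $F$ on the tube as the map $y\mapsto F(y)=F(\cdot+iy)$, and let $\Leb^{p,q}_\alpha$ be the space with norm
\[
 \|F\|_{p,q}=\left(\int_\Omega\|F(y)\|_p^q\,d\mu_\alpha(y)\right)^{1/q}~.
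\]
From now on, $1<p,q<\infty$. A bounded operator on $\Leb^{2,2}_\alpha$ is called {\bf $(p,q)$-bounded} if its restriction to $\Leb^{2,2}_\alpha\cap\Leb^{p,q}_\alpha$ is bounded for $\|\cdot\|_{p,q}$. The {\bf Bergman projection} $P_\alpha$ is the orthogonal projection of $\Leb^{2,2}_\alpha$ onto its subspace of holomorphic functions.

Let $\cL(\xi)=\int_\Omega e^{-2\langle y,\xi\rangle}d\mu_\alpha(y)$. Then
\begin{equation}\label{eqn:L}
 \cL(h^T\xi)=\chi(h)^{-1}\cL(\xi)~.
\end{equation}
If $\xi$ is the trace functional, $\cL(\xi)$ is a convergent Gaussian integral in $T$. Thus $\cL$ is finite and smooth on $\cO$. It is infinite outside $\overline\cO$. By the Paley--Wiener theorem for Bergman spaces (see \cite[Chapter XIII]{FK} and \cite{CP1}), an element $F$ of $\Leb^{2,2}_\alpha$ is holomorphic iff $\widehat{F(y)}(\xi)=e^{-\langle y,\xi\rangle}f(\xi)$ for some function $f$ vanishing outside $\cO$. Consequently,
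\begin{equation}\label{eqn:P}
 \widehat{P_\alpha F(y)}(\xi)=\mathbf 1_\cO(\xi)\,\frac{e^{-\langle y,\xi\rangle}}{\cL(\xi)}\int_\Omega e^{-\langle\tilde y,\xi\rangle}\,\widehat{F(\tilde y)}(\xi)\,d\mu_\alpha(\tilde y)~.
\end{equation}

\subsection{A criterion for boundedness}

A function on $\Omega$ or on a group, with values in an $\Leb^p$-space, will be called {\bf elementary} if it is measurable, bounded and compactly supported.

\begin{definition}
For $\varphi\in C_c^\infty(\cO)$ and elementary $F$, the {\bf synthesis operator} is
\[
 S_\varphi F(y)=\int_He^{-\langle y,\D\rangle}\varphi(h^T\D)F(h\e)\,dh~.
\]
\end{definition}

This is an inverse wavelet transform with a bandlimited wavelet, followed by holomorphic extension to the tube. The following criterion is a variant of the characterizations by Besov spaces in \cite{BBGR,CP2}.

\begin{proposition}\label{prop:crit}
Each $S_\varphi$ extends to a bounded operator on $\Leb^{2,2}_\alpha$, and the following are equivalent:
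\begin{enumerate}
\item[(a)] $P_\alpha$ is $(p,q)$-bounded.
\item[(b)] For every $\varphi\in C_c^\infty(\cO)$, the operator $S_\varphi$ is $(p,q)$-bounded and $(p',q')$-bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi(\xi)=\varphi(\xi)e^{\langle\e,\xi\rangle}\cL(\xi)$, so that $\psi\in C_c^\infty(\cO)$, and put $RF(h\e)=\psi(h^T\D)F(h\e)$. By (\ref{eqn:conj}), $R$ is bounded on all spaces $\Leb^{p,q}_\alpha$. Equations (\ref{eqn:L}) and (\ref{eqn:P}) give $S_\varphi=P_\alpha R$. This proves the first assertion. Since $P_\alpha$ is self-adjoint, it also proves (a) $\Rightarrow$ (b).

For the converse, fix $\varphi\ne0$. At each frequency $\xi\in\cO$, the operator $P_\alpha$ acts on $\Leb^2(\mu_\alpha)$ as a projection of rank one. Hence $S_\varphi S_\varphi^*=P_\alpha RR^*P_\alpha$ acts as the same projection, multiplied by
\[
 c(\xi)=\cL(\xi)^{-1}\int_H|\psi(h^T\xi)|^2e^{-2\langle\e,h^T\xi\rangle}\chi(h)\,dh~.
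\]
By (\ref{eqn:L}), this function is invariant under the dual action, so it is a positive constant $c$. Thus $P_\alpha=c^{-1}S_\varphi S_\varphi^*$, and under (b) both factors are $(p,q)$-bounded.
\end{proof}

\section{Shearing subgroups and decoupling}

\subsection{The subgroup attached to the first column}

In this section we write $d=d_1$, and identify $\bigoplus_{l>1}V_{l1}$ with $\R^d$. Deleting the first block row and column gives data $V',\Omega',H',\cO'$ of the same kind, with $r-1$ blocks. For $r=1$ these are trivial. We regard $V'$ as a subspace of $V$. For $u\in\R^d$ we have
\begin{equation}\label{eqn:split}
 T=\begin{pmatrix}tI&0\\u&T'\end{pmatrix}\quad\Longrightarrow\quad TT^T=Q(t,u)+T'T'^T~,\qquad Q(t,u)=\begin{pmatrix}t^2I&tu^T\\tu&uu^T\end{pmatrix}~.
\end{equation}
The matrices with $t=1$ and $u=0$ give a copy of $H'$ in $H$. Those with $T'=I$ give a normal subgroup $H_1$, which fixes $V'$ pointwise, and $H=H_1\rtimes H'$.

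Let $h_{t,w}\in H_1$ be the element with first column $(t,u)=(t,tw)$, and let $\e_1=Q(1,0)$. Then
\[
 h_{t,w}h_{\tilde t,\tilde w}=h_{t\tilde t,\,w+\tilde w/t}~,\qquad h_{t,w}\e_1=Q(t,tw)~,\qquad h_{t,w}^{-1}\e_1=Q(1/t,-w)~.
\]
A left Haar measure on $H_1$ is $dh=t^{d-1}dt\,dw$, and $\chi(h_{t,w})=t^{\alpha_1}$. We also use the measure
\[
 d\mu_1=t^{\alpha_1-1}dt\,du=t^{\alpha_1+d-1}dt\,dw~.
\]

Linear coordinates $(a,v,z)\in(V')^*\times\R^d\times\R$ on $V^*$ are defined by $a=\xi|_{V'}$ and
\[
 \langle Q(t,u),\xi\rangle=zt^2+2t\,v\cdot u+\rho(a)u\cdot u~.
\]
Here $\rho(a)$ is a symmetric $d\times d$ matrix that depends linearly on $a$. The matrices $Q(t,u)$ are positive semidefinite, and so they lie in $\overline\Omega$. It follows that $\rho(a)$ is positive definite for $a\in\cO'$. Likewise, if $\xi\in\cO$, then $a\in\cO'$ and the whole quadratic form in $(t,u)$ is positive definite. The dual action is
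\[
 h_{t,w}^T(a,v,z)=\left(a,\;t(v+\rho(a)w),\;t^2(z+2v\cdot w+\rho(a)w\cdot w)\right)~.
\]
In particular, $\det h_{t,w}=t^{d+2}$. For $a\in\cO'$ we put
\[
 \omega(\xi)=-\rho(a)^{-1}v~,\qquad\delta(\xi)=z-\rho(a)^{-1}v\cdot v~.
\]
In these nonlinear coordinates, the action becomes
\begin{equation}\label{eqn:action}
 h_{t,w}^T:(a,\omega,\delta)\mapsto(a,\,t(\omega-w),\,t^2\delta)~.
\end{equation}

\begin{remark}
The group $H_1$ is the product of the diagonal group $\{h_{t,0}\}$ and the abelian shearing group $\{h_{1,w}\}$. The generators $(a,v,z)\mapsto(0,\rho(a)w,2v\cdot w)$ of the shears commute, and all their triple products vanish. For the light cone in $\R^4$, the unital algebra that they generate is $\R[X,Y]/(X^3,Y^2-X^2,XY)$, one of the algebras in the list of \cite[Section 4]{FR}.
\end{remark}

\subsection{Decoupling along the shears}

Assume that $d\ge1$. The one deep result that we need is the decoupling theorem for the paraboloid \cite[Theorem 1.1]{BD}, in the following form.

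\begin{theorem}[Bourgain--Demeter]\label{thm:BD}
Let $2\le p\le2+4/d$, $\varepsilon>0$ and $C_1\ge1$. There is a constant $C_2$ with the following property. Let $M\ge1$, and let $Z\subset\R^d$ be a $C_1^{-1}$-separated set of points of norm at most $C_1M$. For $\zeta\in Z$, let $f_\zeta\in\Leb^p(\R^{d+1})$ have spectrum in
\[
 \left\{(v,z):|v-\zeta|\le C_1,\ \left|z-|v|^2\right|\le C_1\right\}~.
\]
Then $\|\sum_\zeta f_\zeta\|_p\le C_2M^\varepsilon\left(\sum_\zeta\|f_\zeta\|_p^2\right)^{1/2}$.
\end{theorem}

To obtain this from the formulation in \cite{BD}, one rescales parabolically and sorts the $f_\zeta$ into boundedly many classes, in each of which the spectra lie in distinct caps of one partition. The inequality persists when the functions depend on further variables. Indeed, we may apply it with those variables fixed and then use Minkowski's inequality, since $p\ge2$.

The exponent that governs all our results is
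\begin{equation}\label{eqn:kappa}
 \kappa(d,p)=\max\left(\frac dp,\ \frac d2,\ d-\frac{d+2}{p}\right)~.
\end{equation}
It is a convex function of $d\ge0$, with $\kappa(0,p)=0$. Given a compact set $K\subset\cO'$ and $C_0\ge1$, define the {\bf plates}
\[
 \Pi_m=\{\xi:a\in K,\ |\omega(\xi)-m|\le C_0,\ |\delta(\xi)|\le C_0\}~,\qquad m\in\Z^d~.
\]
These are compact sets, and $h_{1,m}^T\Pi_m=\Pi_0$ by (\ref{eqn:action}).

\begin{lemma}\label{lem:dec}
Let $d\ge1$, $s=d/\kappa(d,p)$ and $\varepsilon>0$. If $f_m\in\Leb^p(V\times\R^N)$ has spectrum in $\Pi_m$, then for all $R\ge1$,
\[
 \Big\|\sum_{|m|\le R}f_m\Big\|_p\preceq R^{\varepsilon}\Big(\sum_{|m|\le R}\|f_m\|_p^s\Big)^{1/s}~.
\]
\end{lemma}

\begin{proof}
{\bf Case 1:} $2\le p\le2+4/d$, so that $s=2$.

Let $M\ge2$ be an integer, which we will choose independently of $R$. We apply a finite smooth partition of unity in the frequency variable $a$. At the cost of a factor that depends on $M$ but not on $R$, we may thus assume that
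\begin{equation}\label{eqn:rho0}
 \|\rho(a)-\rho_0\|\le M^{-2}
\end{equation}
on all spectra, for one matrix $\rho_0\in\rho(K)$. After a shear, we may also assume that the indices lie in $[0,M^J)^d$, with $M^J\le3MR$. Set all remaining $f_m$ equal to zero. For $0\le j\le J$ and $b\in\Z^d$, let
\[
 F_{j,b}=\sum_{m\in M^j(b+[0,1)^d)}f_m~.
\]
For $j<J$, the function $F_{j+1,b}$ is the sum of the $F_{j,Mb+l}$ with $l\in\{0,\ldots,M-1\}^d$.

Fix $j$ and $b$, and transform the frequencies by the linear map $h_{t,w}^T$ with $t=M^{-j}$ and $w=M^{j+1}b$. By (\ref{eqn:action}), condition (\ref{eqn:rho0}) is preserved, and on the transformed spectrum of $F_{j,Mb+l}$ we have
\[
 |\omega-l|\le C_0+\sqrt d~,\qquad|\delta|\le C_0~.
\]
In particular, $\omega$ and $v$ are $O(M)$. With $\tilde v=-\rho_0^{-1/2}v$, we obtain from (\ref{eqn:rho0}) that
\begin{align*}
 \tilde v&=\rho_0^{-1/2}\rho(a)\omega=\rho_0^{1/2}l+O(1)~,\\
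 z-|\tilde v|^2&=\delta+\left(\rho(a)^{-1}-\rho_0^{-1}\right)v\cdot v=O(1)~.
\end{align*}
The implied constants depend on $K$ and $C_0$, but not on $M$, $j$ or $b$. Hence Theorem \ref{thm:BD} applies in the variables dual to $(\tilde v,z)$, with centers $\rho_0^{1/2}l$ and with $C_1$ independent of $M$. It yields
\[
 \|F_{j+1,b}\|_p\le C_2M^{\varepsilon/2}\Big(\sum_l\|F_{j,Mb+l}\|_p^2\Big)^{1/2}~.
\]
Now choose $M$ so large that $C_2\le M^{\varepsilon/2}$. Iterating over $j$ gives the claim, with the factor $M^{\varepsilon J}\preceq R^\varepsilon$.

{\bf Case 2:} $p<2$ or $p>p_0:=2+4/d$.

Choose $\theta\in C_c^\infty(V^*)$ that equals one near $\Pi_0$ and is supported in a larger plate of the same form. Consider the operator
\[
 (g_m)_{|m|\le R}\mapsto\sum_{|m|\le R}\theta(h_{1,m}^T\D)g_m~,
\]
which maps $(f_m)$ to $\sum f_m$. By (\ref{eqn:conj}), it is bounded from $\ell^1(\Leb^1)$ to $\Leb^1$ and from $\ell^1(\Leb^\infty)$ to $\Leb^\infty$, uniformly in $R$. By Case 1, its norms from $\ell^2(\Leb^2)$ to $\Leb^2$ and from $\ell^2(\Leb^{p_0})$ to $\Leb^{p_0}$ are $\preceq R^\varepsilon$. Complex interpolation gives the desired estimate with $s=p$ if $p<2$, and with $1/s=1-p_0/(2p)$ if $p>p_0$. In both cases $d/s=\kappa(d,p)$.
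\end{proof}

\subsection{Envelope estimates}

We now allow $d=0$ again. For $h=h_{t,w}\in H_1$ let
\[
 B(h)=1+t^{-1}+|w|~,\qquad A(h)=\frac1{\max(1,t)B(h)}~.
\]
For fixed $\xi_0\in\cO$, the point $h^{-T}\xi_0$ has size comparable to $B(h)^2$, and its height $\delta$ above the boundary is comparable to $t^{-2}$. Thus $A$ plays the part of the envelope function of \cite{FR}.

Let $U=\{h_{t,w}:1\le t<2,\ w\in[0,1)^d\}$ and
\[
 g_{j,m}=h_{2^j,0}h_{1,m}=h_{2^j,2^{-j}m}~,\qquad j\in\Z,\ m\in\Z^d~.
\]
The sets $g_{j,m}U$ have equal Haar measure and partition $H_1$. For $h=h_{t,w}\in g_{j,m}U$ we have $2^{|j|}\le2\max(t,t^{-1})$ and $|m|\le t|w|+\sqrt d$. Hence
\begin{equation}\label{eqn:env}
 2^{|j|}A(h)\preceq1~,\qquad(1+|m|)A(h)\preceq1~.
\end{equation}

Fix $\varphi\in C_c^\infty(\cO)$. For elementary $G:H_1\to\Leb^p(V\times\R^N)$ and $g\in H_1$, define
\[
 S^1G(g)=\int_{H_1}e^{-\langle g\e_1,\D\rangle}\varphi(h^T\D)G(h)\,dh~.
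\]

\begin{lemma}\label{lem:env}
Let $1\le\sigma\le d/\kappa(d,p)$ if $d\ge1$, and $\sigma=1$ if $d=0$. For all $\varepsilon,L>0$,
\[
 \|S^1G(g)\|_p^\sigma\preceq\int_{H_1}\left(A(h)^{-3\varepsilon}B(h)^{-L}\right)^\sigma\|G(gh)\|_p^\sigma\,dh~.
\]
\end{lemma}

\begin{proof}
Substituting $gh$ for $h$ and using (\ref{eqn:conj}), we reduce to the case where $g$ is the identity. Let $\theta_h(\xi)=e^{-\langle\e_1,\xi\rangle}\varphi(h^T\xi)$. For $h=h_{t,w}$, this symbol has the same multiplier norm as
\[
 \eta\mapsto e^{-\langle Q(1/t,-w),\eta\rangle}\varphi(\eta)~.
\]
On the support of $\varphi$, the linear form in the exponent is at least $c(t^{-2}+|w|^2)$ for some $c>0$. Its coefficients are $\preceq t^{-2}+|w|^2$. Therefore $\theta_h(\D)$ has norm $\preceq B(h)^{-L}$ on $\Leb^p$. By H\"older's inequality, the functions
\[
 f_{j,m}=\int_{g_{j,m}U}\theta_h(\D)G(h)\,dh
\]
satisfy
\begin{equation}\label{eqn:cell}
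 \|f_{j,m}\|_p^\sigma\preceq\int_{g_{j,m}U}B(h)^{-L\sigma}\|G(h)\|_p^\sigma\,dh~.
\end{equation}

Choose $K$ and $C_0$ such that $\Pi_0$ contains $h^{-T}({\rm supp}\,\varphi)$ for all $h\in\overline U$. Then $h_{2^j,0}^T$ maps the spectrum of $f_{j,m}$ into $\Pi_m$. We apply Lemma \ref{lem:dec} for each $j\in\Z$ and each of the sets $Z_i=\{m:2^i\le1+|m|<2^{i+1}\}$, $i\ge0$. (For $d=0$ there is only one index $m$, and the lemma is not needed.) Since $\sigma\le s$, we get
\begin{align*}
 \Big\|\sum_{j,m}f_{j,m}\Big\|_p&\preceq\sum_{j,i}2^{\varepsilon i}\Big(\sum_{m\in Z_i}\|f_{j,m}\|_p^\sigma\Big)^{1/\sigma}\\
 &\le\Big(\sum_{j,i}2^{-\varepsilon(i+|j|)}\Big)\Big(\sum_{j,m}\left(2^{\varepsilon|j|}(1+|m|)^{2\varepsilon}\|f_{j,m}\|_p\right)^\sigma\Big)^{1/\sigma}~.
\end{align*}
The first factor is finite, and (\ref{eqn:env}) and (\ref{eqn:cell}) bound the second as required.
\end{proof}

\begin{proposition}\label{prop:onestep}
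If $q\,\kappa(d,p)<\alpha_1+d$, then all elementary $G$ satisfy
\[
 \int_{H_1}\|S^1G(g)\|_p^q\,d\mu_1(g)\preceq\int_{H_1}\|G(g)\|_p^q\,d\mu_1(g)~.
\]
\end{proposition}

\begin{proof}
Let $\sigma=\min(q,d/\kappa(d,p))$ if $d\ge1$, and $\sigma=1$ otherwise. Put $\beta=(\alpha_1+d)/q$. The hypothesis and $\alpha_1>0$ imply $\beta>d/\sigma$, so we can fix $\varepsilon>0$ with $\beta>d/\sigma+3\varepsilon$. By the group law,
\[
 \int_{H_1}\|G(gh_{t,w})\|_p^q\,d\mu_1(g)=t^{-\beta q}\int_{H_1}\|G(g)\|_p^q\,d\mu_1(g)~.
\]
We take the norm of $\Leb^{q/\sigma}(\mu_1)$ in Lemma \ref{lem:env} and use Minkowski's inequality. It remains to check that, for large $L$,
\[
 \int_0^\infty\int_{\R^d}\left(\max(1,t)^{3\varepsilon}\,(1+t^{-1}+|w|)^{3\varepsilon-L}\,t^{-\beta}\right)^\sigma t^{d-1}\,dw\,dt<\infty~.
\]
Taking $L$ large ensures convergence in $w$ and as $t\to0$. Convergence as $t\to\infty$ follows from $\sigma(3\varepsilon-\beta)+d<0$.
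\end{proof}

\section{General homogeneous cones}

\subsection{Sufficient conditions}

Proposition \ref{prop:onestep} can be iterated because the restriction map $\xi\mapsto a$ is linear and invariant under $H_1$. This is also the reason for carrying the passive variables in $\R^N$.

\begin{proposition}\label{prop:suff}
Suppose that $q\,\kappa(d_k,p)<\alpha_k+d_k$ for $k=1,\ldots,r$. Then $S_\varphi$ is $(p,q)$-bounded for every $\varphi\in C_c^\infty(\cO)$.
\end{proposition}

\begin{proof}
We show by induction on $r$ that $\|S_\varphi F\|_{p,q}\preceq\|F\|_{p,q}$ for every $N\ge0$ and all elementary $F:\Omega\to\Leb^p(V\times\R^N)$. The assertion then follows by truncation and Fatou's lemma. For $r=1$, the estimate is Proposition \ref{prop:onestep}.

Let $r\ge2$, let $\e'$ be the base point of $\Omega'$, and let $\mu'$ be the measure on $\Omega'$ belonging to $(\alpha_2,\ldots,\alpha_r)$. By (\ref{eqn:split}), each $y\in\Omega$ is uniquely of the form
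\begin{equation}\label{eqn:prod}
 y=gh'\e=g\e_1+y'\quad(g\in H_1,\ y'=h'\e'\in\Omega')~,\qquad d\mu_\alpha(y)=d\mu_1(g)\,d\mu'(y')~.
\end{equation}
Since $H_1$ is normal, the left Haar measure of $H$ in the coordinates $h=h'h_1$ is $dh'\,dh_1$.

Choose $\varphi'\in C_c^\infty(\cO')$ equal to one on the image of ${\rm supp}\,\varphi$ under $\xi\mapsto a$. The dual action of $H_1$ does not change $a$, so $\varphi(h_1^Th'^T\xi)=\varphi'(h'^Ta)\,\varphi(h_1^Th'^T\xi)$. Therefore
\[
 S_\varphi F(g\e_1+y')=\int_{H'}e^{-\langle y',\D'\rangle}\varphi'(h'^T\D')\,E(g,h')\,dh'~,
\]
where $\D'$ acts in the variables of $V'$ only, and
\[
 E(g,h')=\int_{H_1}e^{-\langle g\e_1,\D\rangle}\varphi(h_1^Th'^T\D)F(h'h_1\e)\,dh_1~.
\]
For fixed $g$, the function $E(g,\cdot)$ is elementary. The induction hypothesis, with $N+d_1+1$ passive variables, gives
\begin{equation}\label{eqn:ind}
 \|S_\varphi F\|_{p,q}^q\preceq\int_{H'}\int_{H_1}\|E(g,h')\|_p^q\,d\mu_1(g)\,d\mu'(h'\e')~.
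\end{equation}

Now fix $h'$, and put $G(h_1)=\Lambda_{h'}F(h'h_1\e)$. Since $h'\e_1=\e_1$, equation (\ref{eqn:conj}) shows that
\[
 \Lambda_{h'}E(h'gh'^{-1},h')=S^1G(g)~.
\]
By Proposition \ref{prop:onestep}, with a constant independent of $h'$,
\[
 \int_{H_1}\|E(h'gh'^{-1},h')\|_p^q\,d\mu_1(g)\preceq\int_{H_1}\|F(h'g\e)\|_p^q\,d\mu_1(g)~.
\]
Conjugation by $h'$ acts on first columns by $(t,u)\mapsto(t,T'u)$, so it multiplies $\mu_1$ by a constant. We substitute $h'^{-1}gh'$ for $g$ on both sides and cancel this constant, which leaves
\[
 \int_{H_1}\|E(g,h')\|_p^q\,d\mu_1(g)\preceq\int_{H_1}\|F(gh'\e)\|_p^q\,d\mu_1(g)~.
\]
Inserting this into (\ref{eqn:ind}) and using (\ref{eqn:prod}) completes the induction.
\end{proof}

\subsection{Necessary conditions}

Each of the three terms in (\ref{eqn:kappa}) corresponds to a standard test example. Examples of this kind also underlie the necessary conditions in \cite{BBGR,CP2}. Summing over many scales excludes the endpoints.

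\begin{proposition}\label{prop:nec}
If $S_\varphi$ is $(p,q)$-bounded for every $\varphi\in C_c^\infty(\cO)$, then $q\,\kappa(d_1,p)<\alpha_1+d_1$.
\end{proposition}

\begin{proof}
Write $d=d_1$ and $\beta=(\alpha_1+d)/q$. We may assume $d\ge1$. Fix a closed ball $K_0\subset\cO$. Given $J\ge1$, let $(j,m)$ run through $0\le j<J$ and $m\in\{0,\ldots,2^j-1\}^d$. Let $f=\sum f_{j,m}$, where $f_{j,m}$ is a Schwartz function with spectrum in $g_{j,m}^{-T}K_0$. The maps $g_{j,m}^{-1}$ have first columns $(2^{-j},-2^{-j}m)$, so they are uniformly bounded. Hence all spectra lie in one compact set, independent of $J$. We claim that
\begin{equation}\label{eqn:test}
 \|f\|_p\preceq\Big(\sum_{j,m}2^{j\alpha_1}\|f_{j,m}\|_p^q\Big)^{1/q}~.
\end{equation}

Let $U_0=UU'$, where $U'$ is a compact neighborhood of the identity in $H'$, and let $|U_0|$ be its Haar measure. The sets $g_{j,m}U_0$ are disjoint. Take $\varphi$ equal to one on $U_0^TK_0$. Define $F(h\e)=|U_0|^{-1}f_{j,m}$ for $h\in g_{j,m}U_0$, and $F=0$ elsewhere. Then $S_\varphi F(y)=e^{-\langle y,\D\rangle}f$, and $\|F\|_{p,q}$ is a constant multiple of the right-hand side of (\ref{eqn:test}). For $y$ in a fixed compact ball in $\Omega$, the multiplier $e^{-\langle y,\D\rangle}$ can be inverted on the common compact spectrum, with uniform bounds. Thus $\|f\|_p\preceq\|S_\varphi F(y)\|_p$ for such $y$, and (\ref{eqn:test}) follows.

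Suppose that $\beta\le\gamma$, where $\gamma$ is one of the three terms in (\ref{eqn:kappa}). We will choose functions with $\|f_{j,m}\|_p=2^{-j\gamma}$. Then (\ref{eqn:test}) gives $\|f\|_p\preceq J^{1/q}$.

{\bf Case 1:} $\gamma=d/p$. Here $\beta\le\gamma$ forces $q>p$. Translating the $f_{j,m}$ far away from each other, we achieve $\|f\|_p^p\ge\frac12\sum\|f_{j,m}\|_p^p=J/2$.

{\bf Case 2:} $\gamma=d/2$. Here $q>2$. Let $\xi_{j,m}$ be an interior point of $g_{j,m}^{-T}K_0$, and let $\|\theta\|_p=1$, with the spectrum of $\theta$ in a sufficiently small ball around zero. Take $f_{j,m}(x)=\pm2^{-jd/2}e^{i\langle x,\xi_{j,m}\rangle}\theta(x)$. By Khintchine's inequality, $J^{1/2}\preceq\|f\|_p$ for some choice of signs.

{\bf Case 3:} $\gamma=d-(d+2)/p$. Fix $\theta$ with spectrum in $K_0$, $\|\theta\|_p=1$ and $\theta(0)\ne0$, and take $f_{j,m}=2^{-jd}\,\theta\circ g_{j,m}^{-1}$. This has the required norm, because $\det g_{j,m}=2^{j(d+2)}$. Bernstein's inequality gives $J|\theta(0)|=|f(0)|\preceq\|f\|_p$, while $q>1$.

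In each case we reach a contradiction as $J\to\infty$.
\end{proof}

\subsection{The exact range}

The necessary condition involves only the first column. The next lemma shows that this column can be taken to be the longest one.

\begin{lemma}\label{lem:order}
The blocks can be reordered, without changing $\Delta$ or the collection of numbers $d_k$, so that $d_1=d(\Omega)$.
\end{lemma}

\begin{proof}
Let $d_k=d(\Omega)$. Suppose that $0\ne Y\in V_{kj}$ for some $j<k$. By (\ref{eqn:axioms}), $YY^T$ is a positive scalar, so $X\mapsto XY$ maps $V_{lk}$ injectively into $V_{lj}$ for each $l>k$. This gives $d_j\ge d_k+\dim V_{kj}>d_k$, which is impossible.

Hence $V_{kj}=0$ for all $j<k$. If the index $k$ is moved to the first position, only zero blocks cross the diagonal. Every new condition in (\ref{eqn:axioms}) has one of these zero blocks as a factor, and therefore holds.
\end{proof}

\begin{theorem}\label{thm:main}
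Let $\Omega$ be a homogeneous cone, $d=d(\Omega)$, $\lambda>-1$ and $1<p,q<\infty$. The Bergman projection of $V+i\Omega$ for the measure $\Delta(y)^\lambda dx\,dy$ is $(p,q)$-bounded iff
\begin{equation}\label{eqn:main}
 \max\left(q\,\kappa(d,p),\ q'\kappa(d,p')\right)<2d+2\lambda+2~.
\end{equation}
In particular, it is $\Leb^p$-bounded iff
\begin{equation}\label{eqn:diag}
 \max(p,p')<\min\left(3+\frac{2\lambda+4}{d},\ 4+\frac{4\lambda+4}{d}\right)~,
\end{equation}
where the right-hand side is infinite for $d=0$. For $\lambda=0$, it equals $3+4/d$.
\end{theorem}

\begin{proof}
By (\ref{eqn:lambda}), the projection is $P_\alpha$ with $\alpha_k=d_k+2\lambda+2>0$. By Lemma \ref{lem:order}, we may assume $d_1=d$. Propositions \ref{prop:crit} and \ref{prop:nec} then show that (\ref{eqn:main}) is necessary.

Conversely, assume (\ref{eqn:main}). The function $x\mapsto q\,\kappa(x,p)-(2x+2\lambda+2)$ is convex, and it is negative at $x=0$ and $x=d$. So it is negative at every $d_k$, which is the hypothesis of Proposition \ref{prop:suff}. The same holds for $(p',q')$, and Proposition \ref{prop:crit} gives boundedness.

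Finally, $p\,\kappa(d,p)=\max(d,\,dp/2,\,dp-d-2)$, which turns (\ref{eqn:main}) into (\ref{eqn:diag}) when $q=p$.
\end{proof}

\section{Symmetric domains of tube type}

We first specialize the theorem to the setting of the conjecture.

\begin{corollary}\label{cor:symm}
Let $\Omega$ be an irreducible symmetric cone of rank $r\ge2$ and dimension $n$, let $\nu>n/r-1$, and let $1<p<\infty$. The Bergman projection for the measure $\Delta(y)^{\nu-n/r}dx\,dy$ is $\Leb^p$-bounded iff $p_\nu'<p<p_\nu$.
\end{corollary}

\begin{proof}
With $d=2n/r-2$ and $\lambda=\nu-d/2-1$, the two numbers on the right of (\ref{eqn:diag}) are $2+(2\nu+2)/d$ and $2+4\nu/d$. Their minimum is the number $p_\nu$ in (\ref{eqn:pnu}).
\end{proof}

The passage to bounded domains uses the transfer principle of B\'ekoll\'e and Bonami \cite{BB}; see also \cite{BGN}. We give the short argument.

\begin{corollary}\label{cor:bounded}
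Let $\mathcal D\subset\mathbb C^n$ be an irreducible bounded symmetric domain of tube type and rank $r\ge2$, in its circled realization, and let $1<p<\infty$. Its Bergman projection $P_{\mathcal D}$ is bounded on $\Leb^p(\mathcal D)$ iff
\[
 \frac{3n-r}{2n}<p<\frac{3n-r}{n-r}~.
\]
\end{corollary}

\begin{proof}
By Corollary \ref{cor:symm} with $\nu=n/r$, this is the exact range for the Bergman projection $P$ of the associated tube. The Cayley transform is biholomorphic from $\{\zeta:\Delta(\e-\zeta)\ne0\}$ onto $\{\zeta:\Delta(\zeta+i\e)\ne0\}$, and it maps $\mathcal D$ onto the tube \cite[Chapter X]{FK}. The two projections are intertwined by composition with this map and multiplication by its Jacobian. The modulus of the Jacobian is bounded above and below on compact subsets of its domain.

Assume that $P$ is $\Leb^p$-bounded. For fixed $\zeta$, the polynomial $\tau\mapsto\Delta(\e-\tau\zeta)$ equals one at $\tau=0$. So for any two points of $\overline{\mathcal D}$ there is a $\tau$ with $|\tau|=1$ such that $\Delta(\e-\tau\,\cdot)$ vanishes at neither. By compactness, $\mathcal D$ has a finite measurable partition $(E_i)$ such that, for each pair $(i,j)$, one such $\tau$ works on the closure of $E_i\cup E_j$. Multiplication by $\tau$ is an automorphism of $\mathcal D$. Hence each $\mathbf 1_{E_i}P_{\mathcal D}\mathbf 1_{E_j}$ is $\Leb^p$-bounded, and so is $P_{\mathcal D}$.

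Conversely, assume that $P_{\mathcal D}$ is $\Leb^p$-bounded, and let $E$ be the intersection of the tube with the unit ball. Since $\Delta(\zeta+i\e)\ne0$ on $\overline E$, the operator $\mathbf 1_EP\mathbf 1_E$ is $\Leb^p$-bounded. As $P$ commutes with dilations, $\mathbf 1_{RE}P\mathbf 1_{RE}$ has the same norm for all $R>0$. Letting $R\to\infty$ shows that $P$ is $\Leb^p$-bounded.
\end{proof}

\begin{remark}
Here are some unweighted examples.
\begin{itemize}
\item For the Siegel upper half space of degree $r\ge2$ we have $d=r-1$. In degree three the exact range is $5/4<p<5$, whereas Theorem \ref{thm:cited}(a) gives $4/3<p<4$.
\item For the exceptional cone of dimension $27$ we have $d=16$, and the range is $13/9<p<13/4$.
\item The positive definite $3\times3$ matrices with $y_{21}=0$ form a nonsymmetric homogeneous cone with $(d_1,d_2,d_3)=(1,1,0)$, so the range is $7/6<p<7$. The dual cone has $(d_1,d_2,d_3)=(2,0,0)$, and its range is $5/4<p<5$.
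\end{itemize}
\end{remark}

\section*{Concluding remarks}

For symmetric cones, boundedness of the Bergman projection is closely tied to the duality of Bergman spaces and to a Hardy inequality for the generalized wave operator $\Delta(\partial)$. Corollary \ref{cor:symm} can be inserted directly into the equivalences proved in \cite{BBGRS}.

Two questions are not settled here. For an arbitrary vector weight $\alpha$, Proposition \ref{prop:suff} imposes one condition for each column, and we have proved necessity only for the first. Also, we have not treated Siegel domains of the second kind, and hence not the bounded symmetric domains that are not of tube type. There the translation group $V$ is replaced by a two-step nilpotent group, and we do not know whether decoupling for the paraboloid suffices to find the exact range.

\end{document}
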